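\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Oscr}{\mathcal O}
\newcommand{\Dscr}{\mathcal D}
\newcommand{\gf}{\mathfrak g}
\newcommand{\af}{\mathfrak a}
\newcommand{\mf}{\mathfrak m}
\newcommand{\nf}{\mathfrak n}
\newcommand{\pf}{\mathfrak p}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemmas}{Lemma}[subsection]
\newtheorem{propositions}[lemmas]{Proposition}
\newtheorem{theorems}[lemmas]{Theorem}
\newtheorem{corollarys}[lemmas]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
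\newtheorem{definitions}[lemmas]{Definition}
\newtheorem{examples}[lemmas]{Example}
\newtheorem{questions}[lemmas]{Question}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{remarks}[lemmas]{Remark}

\title[Simplicity of rings of differential operators]
{Simplicity of rings of differential operators\\ on rings of invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rings of differential operators, Invariant theory, Local cohomology,
Finite F-representation type}
\subjclass[2020]{Primary 16S32, 13A50, 13A35; Secondary 13D45, 14F10}

\begin{document}

\begin{abstract}
Levasseur and Stafford asked whether the invariants of a reductive group
acting linearly on a polynomial ring of characteristic zero always have a
simple ring of differential operators. We show that the answer is no: for
a representation of $\GL_2$, this ring has a one-dimensional module. We also
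show that the answer is yes whenever the weights satisfy an explicit
inequality, which is exact for a family of our examples. This covers all
representations of $\SL_2$ and, up to trivial summands, all but finitely many
representations of each simple group. In prime characteristic we prove the
converse of the theorem of Smith and Van den Bergh: an F-finite, F-split domain
has a simple ring of differential operators if and only if it is strongly
F-regular and has finite F-representation type. We also remove the grading from
their theorem on direct summands.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $R$ be a finitely generated domain over a field $k$, and let $D(R)$ be its
ring of $k$-linear differential operators. Smoothness of $R$ guarantees that
$D(R)$ is simple. For singular $R$ simplicity can fail \cite{BGG}, even when the
singularities are rational \cite{Mallory}. Quotient singularities have long been
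expected to behave like smooth varieties in this respect. The following
statement originates in a question of Levasseur and Stafford \cite{LS}; see also
\cite{Schwarz} and \cite[Conjecture 1.1]{SV}.

\begin{conjecture}\label{conLS}
If a linearly reductive group $G$ acts on a finite dimensional vector space $W$,
then $D(S(W)^G)$ is simple.
\end{conjecture}

The Reynolds operator makes $S(W)^G$ a direct summand of $S(W)$. Smith and Van
den Bergh suggested that this alone should be responsible for simplicity
\cite[Conjecture 1.2]{SV}.

\begin{conjecture}\label{conSV}
Simplicity of the ring of differential operators passes from a $k$-algebra $S$
to every subalgebra $R$ which is an $R$-module direct summand of $S$.
\end{conjecture}

In characteristic zero, Conjecture \ref{conLS} is known for finite groups
\cite{Kantor}, for tori \cite{MV}, for the classical rings of invariants
\cite{LS}, and for some representations of $\SL_2$ \cite{VdBsl2}. Among related
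results, Hsu has recently proved simplicity for a large class of cones over
generalized Grassmannians \cite{Hsu}, and Tikaradze has proved it for quantum
Hamiltonian reductions at very generic parameters \cite{Tikaradze}.

In characteristic $p$, the main theorem of \cite{SV} states that $D(R)$ is
simple if $R$ is complete local or graded, is strongly F-regular, and has finite
F-representation type (FFRT). Its hypotheses hold for graded direct summands of
polynomial rings. In the graded case the conclusion was later refined to a
Bernstein inequality \cite{AHJ}. Smith and Van den Bergh proposed to reach
characteristic zero by reduction modulo $p$, but Jeffries and Singh showed that
differential operators on invariant rings need not lift \cite{JS}. To our
knowledge both conjectures have remained open in characteristic zero.

\medskip

We show that both are false.

\begin{theorem}\label{thA}
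Let $k$ be a field of characteristic zero, let $U$ be the standard
representation of $G=\GL_2$, and put
\[
W=(U\otimes{\det}^{2})^{\oplus3}\oplus(U\otimes\det)\oplus({\det}^{-1})^{\oplus3},
\qquad R=S(W)^G .
\]
Then $D(R)$ has a module of dimension one over $k$. In particular $D(R)$ is not
simple.
\end{theorem}

The module in question is a local cohomology module of $R$. The same
construction gives a counterexample with an isolated singularity, namely the
cone over $\operatorname{Gr}(2,4)\times\PP^1$ polarized by $\Oscr(1,2)$.

Nevertheless Conjecture \ref{conLS} is true for most representations. For a real
number $t$ write $t_+=\max(t,0)$.

\begin{theorem}\label{thB}
Let $G$ be a complex reductive group, not necessarily connected, with maximal
torus $T$ and set of roots $\Phi$. Let $\beta_1,\dots,\beta_d$ be the weights of
a representation $W$, listed with multiplicity. Assume that
\begin{equation}\label{good}
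\sum_{i=1}^d\langle\lambda,\beta_i\rangle_+>
\sum_{\alpha\in\Phi}\langle\lambda,\alpha\rangle_+
\qquad\text{for all }\ 0\neq\lambda\in\Hom(\Gm,T)\otimes\RR .
\end{equation}
Then $D(S(W)^G)$ is simple.
\end{theorem}

This settles Conjecture \ref{conLS} for every representation of $\SL_2$, for the
invariants of any number of matrices, and, up to trivial summands, for all but
finitely many representations of any given connected simple group. The strict
inequality cannot be replaced by a weak one. In fact, for the cones over
$\operatorname{Gr}(2,4)\times\PP^{m-1}$ polarized by $\Oscr(1,b)$, condition
\eqref{good} is necessary as well as sufficient. The proof of Theorem \ref{thB}
interprets \eqref{good} as the square integrability of an integral kernel for
the Reynolds operator, and then applies the decomposition theorem.

\medskip

In prime characteristic we find that the sufficient condition of \cite{SV} is
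also necessary, and that neither completeness nor a grading is needed.

\begin{theorem}\label{thC}
Let $R$ be an F-finite Noetherian domain of characteristic $p>0$.
\begin{enumerate}
\item If $D(R)$ is simple, then $R$ has FFRT.
\item If $R$ is F-split, then $D(R)$ is simple if and only if $R$ is strongly
F-regular and has FFRT.
\end{enumerate}
\end{theorem}

It follows that strong F-regularity alone does not imply simplicity. We also
obtain the following form of Conjecture \ref{conSV}, and we show by an example
that its F-splitting hypothesis cannot be dropped.

\begin{theorem}\label{thD}
Let $R\subset S$ be finitely generated domains over a perfect field of
characteristic $p>0$, with $R$ an $R$-module direct summand of $S$. If $S$ is
F-split and $D(S)$ is simple (for instance, if $S$ is regular), then $D(R)$ is
simple.
\end{theorem}

Section \ref{sec2} collects standard facts. In Section \ref{sec3} we study FFRT
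for ungraded rings and prove that it descends to direct summands. Theorems
\ref{thC} and \ref{thD} are proved in Section \ref{sec4}. Section \ref{sec5}
contains the proofs of Theorems \ref{thA} and \ref{thB}, which use nothing from
prime characteristic. It ends with the case that we do not settle, that of an
arbitrary representation of a semisimple group.

\section{Generalities}\label{sec2}

\subsection{Ideals and modules}

We use Grothendieck's differential operators. Thus the operators of order zero
are the elements of $R$, and $\theta$ has order at most $n$ if $[\theta,r]$ has
order at most $n-1$ for every $r\in R$. The following facts are well known.

\begin{lemmas}\label{basic}
Let $R$ be a commutative Noetherian ring.
\begin{enumerate}
\item Every non-zero two-sided ideal of $D(R)$ contains a non-zero element
of $R$.
\item If $\rho:S\to R$ is an $R$-linear splitting of an inclusion of algebras
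$R\subset S$, then $\rho\circ P|_R\in D(R)$ for all $P\in D(S)$.
\item If some local cohomology module $H^i_J(R)$ is non-zero and is killed by a
non-zero element of $R$, then $D(R)$ is not simple.
\end{enumerate}
\end{lemmas}

\begin{proof}
A non-zero element of least order in an ideal commutes with $R$, which gives
(1). Part (2) follows by induction on the order, since
$[\rho P|_R,r]=\rho[P,r]|_R$. Differential operators extend uniquely to
localizations. So the \v Cech complex on generators of $J$ is a complex of
$D(R)$-modules, and $H^i_J(R)$ is a $D(R)$-module \cite{Lyubeznik}. In the
situation of (3) its annihilator is a non-zero proper two-sided ideal.
\end{proof}

Part (3) underlies Van den Bergh's theorem that simplicity of $D(R)$ forces $R$
to be Cohen--Macaulay \cite{VdBtori}; see also \cite{BE}.

\subsection{Prime characteristic}\label{ssec22}

In this subsection and in Sections \ref{sec3} and \ref{sec4}, all commutative
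rings are Noetherian of characteristic $p>0$ and are F-finite, that is, finite
over their subrings of $p$-th powers. Here $D(R)$ denotes the $\ZZ$-linear
operators. They are automatically linear over any perfect subfield of $R$.

As in \cite{SV}, ${}^eM$ is the module obtained from $M$ by restriction of
scalars along the $e$-th power $F^e$ of Frobenius. Put
$\Lambda_e=\End_R({}^eR)$, regarded as a ring of additive maps $R\to R$. Then
\begin{equation}\label{union}
D(R)=\bigcup_{e\ge0}\Lambda_e
\end{equation}
by \cite{Yekutieli}, \cite[\S2.5]{SV}. The inclusion
$\Lambda_f\subset\Lambda_{e+f}$ is given by the functor ${}^e(-)$.

The ring $R$ is \emph{F-split} if $F:R\to{}^1R$ splits. A domain $R$ is
\emph{strongly F-regular} if for each $c\ne0$ there are $f\ge1$ and an
$R$-linear map ${}^fR\to R$ sending $c$ to $1$. Regular domains are strongly
F-regular, and strongly F-regular domains are F-split. A subring which is a
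direct summand of a strongly F-regular domain is strongly F-regular \cite{HH}.
We also need the following theorem of Smith \cite{Smith}.

\begin{theorems}\label{smith}
An F-split domain $R$ is strongly F-regular if and only if it is a simple
$D(R)$-module.
\end{theorems}

\section{Frobenius direct images}\label{sec3}

\subsection{Finite F-representation type without a grading}

For a finitely generated $R$-module $M$, let $\add M$ be the category of direct
summands of the modules $M^{\oplus n}$. A finitely generated module $N$ lies in
$\add M$ exactly when $\mathrm{id}_N$ is a sum of maps factoring through $M$.
Equivalently, the composition map
\begin{equation}\label{trace}
\Hom_R(M,N)\otimes_R\Hom_R(N,M)\longrightarrow\End_R(N)
\end{equation}
is surjective. The cokernel of \eqref{trace} is finitely generated, and its
formation commutes with flat base change.

\begin{definitions}
The ring $R$ has \emph{FFRT} if there is a finitely generated module $M$ such
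that ${}^eR\in\add M$ for all $e$.
\end{definitions}

\begin{lemmas}\label{stable}
Put $M_e=R\oplus{}^1R\oplus\dots\oplus{}^eR$. Then $R$ has FFRT if and only if
${}^{e+1}R\in\add M_e$ for some $e$. In that case ${}^1M_e\in\add M_e$, and
${}^fR\in\add M_e$ for all $f$.
\end{lemmas}

\begin{proof}
If ${}^{e+1}R\in\add M_e$, then ${}^1M_e\in\add M_e$. By induction all the
modules ${}^fR$ then lie in $\add M_e$.

Conversely, suppose that all ${}^eR$ lie in $\add M$. Let $Z_e$ be the set of
primes $\pf$ with ${}^{e+1}R_\pf\notin\add(M_e)_\pf$. It is closed, being the
support of the cokernel of a map \eqref{trace}. Applying ${}^1(-)$, which
commutes with localization, shows that $Z_{e+1}\subset Z_e$.

Fix $\pf$, and let $\widehat R$ be the completion of $R_\pf$. By the
Krull--Schmidt theorem, $\add(M\otimes\widehat R)$ has finitely many
indecomposable objects up to isomorphism. So its ascending chain of
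subcategories $\add(M_e\otimes\widehat R)$ becomes stationary. By faithful
flatness, $\pf\notin Z_e$ for large $e$. Thus $\bigcap_e Z_e=\emptyset$, and
since $\Spec R$ is Noetherian, some $Z_e$ is empty.
\end{proof}

For complete local rings our definition agrees with
\cite[Definition 3.1.1]{SV}, by the Krull--Schmidt theorem. It also agrees with
it for graded rings. To see this, take the component of degree zero in an
expression of the identity of ${}^{e+1}R$ as a sum of maps factoring through
$M_e$.

\subsection{Descent to direct summands}

The next result was proved in \cite[Propositions 3.1.4 and 3.1.6]{SV} for finite
extensions and for graded extensions. In place of the grading we use the fact
that $p^{-1}$-linear maps contract degrees, an observation due to Anderson
\cite{Anderson} and developed by Blickle \cite{Blickle}.

\begin{propositions}\label{descent}
Let $R\subset S$ be finitely generated algebras over a perfect field $k$, and
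assume that the inclusion splits over $R$. If $S$ has FFRT, then so does $R$.
\end{propositions}

\begin{proof}
By Lemma \ref{stable} there is a finitely generated $S$-module $M$ which has $S$
as a direct summand and admits a split $S$-linear injection
\[
\varphi=(\varphi_1,\dots,\varphi_n):{}^1M\longrightarrow M^{\oplus n}.
\]
Each $\varphi_i$ is an additive map $M\to M$ with
$\varphi_i(s^pu)=s\varphi_i(u)$. We first construct a finitely generated
$R$-submodule $N\subset M$ which contains $1\in S\subset M$ and is stable under
all the $\varphi_i$.

Choose algebra generators $s_1,\dots,s_d$ of $S$ and module generators $u_l$ of
$M$. Let $M_{\le t}$ be the $k$-span of the elements $s^\nu u_l$ with
$|\nu|\le t$. Write $R=\sum_jR^pr_j$, a finite sum, and put
$\psi_{ij}(u)=\varphi_i(r_ju)$. Choose $C$ such that
$\psi_{ij}(s^\nu u_l)\in M_{\le C}$ for all $i,j,l$ and all
$\nu\in\{0,\dots,p-1\}^d$. For $\kappa\in k$ we have
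\[
\psi_{ij}(\kappa s^{p\mu+\nu}u_l)=\kappa^{1/p}s^\mu\psi_{ij}(s^\nu u_l),
\]
so that $\psi_{ij}(M_{\le t})\subset M_{\le t/p+C}$. Fix $t\ge2C$ with
$1\in M_{\le t}$. Then $M_{\le t}$ is finite dimensional and is stable under
every $\psi_{ij}$. Put $N=RM_{\le t}$. If $r=\sum_jc_j^pr_j$ with $c_j\in R$,
and $u\in M_{\le t}$, then $\varphi_i(ru)=\sum_jc_j\psi_{ij}(u)\in N$. So $N$
has the required properties.

Iterating $\varphi$ gives split injections ${}^fM\to M^{\oplus n^f}$ whose
components are the $f$-fold composites of the $\varphi_i$. The composite
\[
{}^fR\longrightarrow{}^fS\longrightarrow{}^fM\longrightarrow M^{\oplus n^f}
\]
is a split injection of $R$-modules. Its image lies in $N^{\oplus n^f}$, because
$R\subset N$. Restricting a left inverse to $N^{\oplus n^f}$, we conclude that
${}^fR\in\add N$ for every $f$.
\end{proof}

\section{Simplicity in prime characteristic}\label{sec4}

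\subsection{The criterion}

\begin{proof}[Proof of Theorem \ref{thC}]
(1) Since ${}^1R$ is finitely generated and has positive rank, there is a
non-zero $R$-linear map $\varphi:{}^1R\to R$. The operator
$\theta=F\circ\varphi\in\Lambda_1$ is non-zero. If $D(R)$ is simple, then by
\eqref{union} we can write
\[
1=\sum_iP_i\,\theta\,Q_i\qquad\text{with }P_i,Q_i\in\Lambda_{e+1}
\]
for some $e\ge0$. As an element of $\Lambda_{e+1}$, the operator $\theta$ is the
composite of ${}^e\varphi:{}^{e+1}R\to{}^eR$ and ${}^eF:{}^eR\to{}^{e+1}R$.
Hence ${}^{e+1}R\in\add{}^eR$, and $R$ has FFRT by Lemma \ref{stable}.

(2) Suppose that $D(R)$ is simple. If $J\subset R$ is a non-zero
$D(R)$-submodule, then $J$ is an ideal of $R$ and kills the $D(R)$-module $R/J$.
This forces $R/J=0$. So $R$ is strongly F-regular by Theorem \ref{smith}, and it
has FFRT by (1).

Conversely, suppose that $R$ is strongly F-regular and has FFRT. As $R$ is
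F-split, ${}^iR$ is a summand of ${}^{i+1}R$ for each $i$. So Lemma \ref{stable}
provides $e$ such that ${}^{e+f}R\in\add{}^eR$ for all $f$.

Let $I$ be a non-zero two-sided ideal of $D(R)$, and take $0\ne c\in I\cap R$.
Choose $\varphi:{}^fR\to R$ with $\varphi(c)=1$. Define
$\iota=F^f:R\to{}^fR$ and $\psi:{}^fR\to R$, $\psi(r)=\varphi(cr)$. Then
$\psi\iota=\mathrm{id}_R$, and the operator
$\pi=\iota\psi=(F^f\varphi)\circ c$ lies in $I$. Write the identity of
${}^{e+f}R$ as $\sum_iu_iv_i$, with $v_i:{}^{e+f}R\to{}^eR$ and
$u_i:{}^eR\to{}^{e+f}R$. Then in $\Lambda_{e+f}$ we have
\[
1=\sum_i(u_i\circ{}^e\psi)\;\pi\;({}^e\iota\circ v_i)\in I.\qedhere
\]
\end{proof}

\begin{corollarys}
For every prime $p$, the hypersurface
\[
R=\mathbb F_p[r,s,t,u,v,w,x,y,z]/(su^2x^2+sv^2y^2+tuxvy+rw^2z^2)
\]
is strongly F-regular, but $D(R)$ is not simple.
\end{corollarys}

\begin{proof}
Singh and Swanson \cite[Theorem 5.1]{SS} showed that $R$ is an F-regular domain
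and that $H^3_{(x,y,z)}(R)$ has infinitely many associated primes. Being
Gorenstein, $R$ is strongly F-regular \cite{HH}. Local cohomology modules of a
ring with FFRT have finitely many associated primes \cite{TT,DQ}. So $R$ does
not have FFRT, and Theorem \ref{thC}(1) applies.
\end{proof}

\subsection{Direct summands}

\begin{proof}[Proof of Theorem \ref{thD}]
By Theorem \ref{thC}, $S$ is strongly F-regular and has FFRT. The first property
passes to $R$ by \S\ref{ssec22}, and the second by Proposition \ref{descent}.
Now apply Theorem \ref{thC} to $R$. A regular domain $S$ satisfies the
hypotheses, because it is strongly F-regular and all ${}^eS$ are projective.
\end{proof}

\begin{examples}
Without the F-splitting of $S$, Conjecture \ref{conSV} fails in every prime
characteristic. Let $k$ be perfect and put
\[
S=k[t^2,t^3,u,z_1,z_2]\subset\widetilde S=k[t,u,z_1,z_2].
\]
The ring $S$ contains $\widetilde S^p$ and is free over it, of rank $n$ say. For
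$q=p^e\ge p$ the rings $S^q$ and $\widetilde S^q$ have the same fraction field,
so $\End_{S^q}(S)=\End_{\widetilde S^q}(S)$. By \eqref{union}, $D(S)$ is the
ring of $n\times n$ matrices over $D(\widetilde S^p)$. Hence it is simple.

Give $t,u$ weight $1$ and $z_1,z_2$ weight $-1$. Let $R\subset\widetilde R$ be
the parts of weight zero in $S\subset\widetilde S$, so that $R$ is a direct
summand of $S$. Let $\mf$ be the irrelevant ideal of $R$. The ring
$\widetilde R=k[tz_1,tz_2,uz_1,uz_2]$ is Cohen--Macaulay of dimension three and
is finite over $R$. The quotient $\widetilde R/R$ is spanned by the monomials in
which $t$ has exponent one. The ring $R$ acts on it through the map
$R\to k[uz_1,uz_2]$ given by $t\mapsto0$, and multiplication by $u/t$ identifies
it with the ideal $(uz_1,uz_2)$ of this polynomial ring. Therefore
$H^2_\mf(R)\cong H^1_\mf(\widetilde R/R)\cong k$. By Lemma \ref{basic}(3),
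$D(R)$ is not simple.
\end{examples}

\section{Characteristic zero}\label{sec5}

Rings of invariants are Cohen--Macaulay, so local cohomology at the irrelevant
ideal cannot produce a counterexample as it did above. We will use another
ideal.

\subsection{Local cohomology of a quadric}

Let $k$ be a field of characteristic zero, and fix integers $a\ge b\ge1$. Put
\[
P=k[x_1,x_2,x_3,y_1,y_2,y_3],\qquad q=x_1y_1+x_2y_2+x_3y_3,\qquad B=P/(q),
\]
with $\deg x_i=a$ and $\deg y_i=b$. Let $I=(y_1,y_2,y_3)B$. Local cohomology
supported in this ideal is familiar from Singh's example of $p$-torsion
\cite{Singh}. What we need is that $H^2_I(B)$ is bounded below and begins in
degree $a-2b$, which may be negative.

\begin{lemmas}\label{quadric}
\leavevmode
\begin{enumerate}
\item $H^2_I(B)_n=0$ for $n<a-2b$, and $H^2_I(B)_{a-2b}\ne0$. The latter space
is one-dimensional if $a>b$.
\item If $a=b$, then $H^3_I(B)_n=0$ for $n\ge0$.
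\end{enumerate}
\end{lemmas}

\begin{proof}
The only non-zero local cohomology module of $P$ with support in $(y_1,y_2,y_3)$
is $H=H^3_{(y)}(P)$. So there is an exact sequence
\[
0\to H^2_I(B)\to H(-a-b)\xrightarrow{\ q\ }H\to H^3_I(B)\to0 .
\]
Identify $H$ with the vector space $k[x_1,x_2,x_3,w_1,w_2,w_3]$ by sending the
monomial $x^\mu w^\nu$ to the class of
$\nu!\,x^\mu y_1^{-\nu_1-1}y_2^{-\nu_2-1}y_3^{-\nu_3-1}$. Then $y_i$ acts as
$\partial/\partial w_i$, and $q$ acts as $E=\sum_ix_i\,\partial/\partial w_i$.
Let $H^{i,j}$ be the space of forms of degree $i$ in $x$ and degree $j$ in $w$.
It lies in degree $ai-b(j+3)$ of $H$.

Put $E'=\sum_iw_i\,\partial/\partial x_i$. The operators $E$, $E'$ and $[E,E']$
define a representation of $\mathfrak{sl}_2$ on each finite dimensional space
$\bigoplus_{i+j=l}H^{i,j}$, and $H^{i,j}$ is the weight space of weight $i-j$.
In characteristic zero, $E$ is therefore injective on $H^{i,j}$ for $i<j$, and
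its image contains $H^{i,j}$ for $i>j$.

The kernel of $E$ on $H^{i,j}$ contributes to $H^2_I(B)$ in degree
$a-2b+(ai-bj)$. It vanishes unless $i\ge j$. In that case $ai-bj\ge0$, and if
$a>b$ equality holds only for $i=j=0$. Since $H^{0,0}=k$ is killed by $E$, this
proves (1). The cokernel of $E$ is spanned by the images of the $H^{i,j}$ with
$i\le j$. For $a=b$ these have degree at most $-3b$, which proves (2).
\end{proof}

\subsection{The counterexamples}\label{ssec52}

Let $m\ge2$, and let $C=k[z_1,\dots,z_m]$, with its standard grading and
irrelevant ideal $\nf$. Consider the Segre product
\[
R=R(a,b,m)=\bigoplus_{n\ge0}B_n\otimes_kC_n ,
\]
graded by $n$.

This is a ring of invariants. Let $U$ and $\chi$ be the standard representations
of the two factors of $G=\SL_2\times\Gm$, and put
\begin{equation}\label{rep}
W=(U\otimes\chi^a)^{\oplus3}\oplus(U\otimes\chi^{2b-a})
\oplus(\chi^{-2})^{\oplus m}.
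\end{equation}
By the fundamental theorems of invariant theory, the $\SL_2$-invariants of four
copies of $U$ are generated by the determinants $[ij]$, subject only to the
Pl\"ucker relation. If we set
\[
x_1=[23],\quad x_2=[31],\quad x_3=[12],\quad y_i=[i4],
\]
this relation reads $q=0$. Hence $S(W)^{\SL_2}=B\otimes C$. The group $\Gm$ acts
on $x_i$, $y_i$ and $z_j$ with weights $2a$, $2b$ and $-2$, so $S(W)^G=R$.

Let $J\subset R$ be the ideal generated by $y_i\otimes C_b$ for $i=1,2,3$. The
following calculation is a K\"unneth formula of the kind found in \cite{GW} and
\cite{LZ}.

\begin{propositions}\label{kunneth}
Assume that $a=b$ or $m\ge3$. Then there is an isomorphism of graded $R$-modules
\[
H^{m+1}_J(R)\cong\bigoplus_{a-2b\le n\le-m}H^2_I(B)_n\otimes_kH^m_\nf(C)_n .
\]
If moreover $2b-a\ge m$, then $D(R)$ is not simple.
\end{propositions}

\begin{proof}
Let $A=B\otimes C$, with its natural bigrading. For a bigraded $A$-module $M$,
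write $M_\Delta=\bigoplus_nM_{n,n}$. This is an exact functor, and $A_\Delta=R$.
Applying it to the \v Cech complex on the generators of $J$ gives
$H^i_J(R)=H^i_{JA}(A)_\Delta$.

The ideal $JA=IA\cdot(\nf A)^b$ has the same radical as $IA\cap\nf A$. So we
have the bigraded Mayer--Vietoris sequence
\begin{multline*}
H^{m+1}_{IA}(A)\oplus H^{m+1}_{\nf A}(A)\to H^{m+1}_{JA}(A)\\
\to H^{m+2}_{IA+\nf A}(A)\to H^{m+2}_{IA}(A)\oplus H^{m+2}_{\nf A}(A).
\end{multline*}
We have $H^i_{\nf A}(A)=0$ for $i>m$. Also $H^i_{IA}(A)=H^i_I(B)\otimes C$
vanishes for $i>3$. Thus the outer terms vanish, except possibly for
$H^3_I(B)\otimes C$ when $m=2$. In that case $a=b$, and
$(H^3_I(B)\otimes C)_\Delta=0$ by Lemma \ref{quadric}(2).

The \v Cech complex of $A$ on $y_1,y_2,y_3,z_1,\dots,z_m$ is the tensor product
over $k$ of the \v Cech complexes of $B$ and $C$. Hence
\[
H^{m+1}_J(R)\cong H^{m+2}_{IA+\nf A}(A)_\Delta
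=\bigl(H^2_I(B)\otimes H^m_\nf(C)\bigr)_\Delta .
\]
The space $H^m_\nf(C)_n$ is non-zero exactly for $n\le-m$. Together with Lemma
\ref{quadric}(1), this gives the stated formula.

If $2b-a\ge m$, the summand with $n=a-2b$ is non-zero. Since the module lives in
finitely many degrees, it is killed by every homogeneous element of $R$ of large
degree. Now apply Lemma \ref{basic}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Take $(a,b,m)=(5,4,3)$. The element $(-1,-1)\in\SL_2\times\Gm$ acts trivially on
\eqref{rep}. The quotient by this element is $\GL_2$, with standard
representation $U\otimes\chi$ and determinant $\chi^2$. So \eqref{rep} is the
representation in the theorem. By Proposition \ref{kunneth} and Lemma
\ref{quadric}(1), the $D(R)$-module
\[
H^4_J(R)\cong H^2_I(B)_{-3}\otimes H^3_\nf(C)_{-3}
\]
is one-dimensional.
\end{proof}

\begin{examples}
The ring $R(b,b,m)$ is the homogeneous coordinate ring of
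$\operatorname{Gr}(2,4)\times\PP^{m-1}$ with respect to $\Oscr(1,b)$. For
$b=m=2$ we obtain a six-dimensional isolated singularity, which is the ring of
invariants of $\SL_2\times\Gm$ on
$(U\otimes\chi)^{\oplus4}\oplus(\chi^{-1})^{\oplus2}$. Its local cohomology
module $H^3_J(R)$ is non-zero and is killed by the irrelevant ideal.
\end{examples}

\begin{remarks}
The rings $R(a,b,m)$ are defined over $\ZZ$. Modulo an odd prime $p$, the
quadric $B\otimes C$ is strongly F-regular and has a simple ring of differential
operators \cite[Corollary 4.2.3 and its proof]{SV}. By Theorem \ref{thD}, the
reduction of $R(a,b,m)$ also has a simple ring of differential operators. So
even for rings of invariants, simplicity modulo every odd prime does not imply
simplicity in characteristic zero.
\end{remarks}

\subsection{A criterion for simplicity}

From now on $k=\CC$. Let $G$ be reductive, and put $V=W^*$, $S=S(W)=\CC[V]$ and
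$R=S^G$. Fix a maximal compact subgroup $K\subset G$ which contains the maximal
compact subgroup of $T$. Writing $\int_K$ for integration against the Haar
probability measure, the Reynolds operator is
\[
\rho(s)(v)=\int_Ks(gv).
\]
We regard $\rho$ as an element of the $D(S)$-bimodule $\End_\CC(S)$.

Condition \eqref{good} says that the sum of the positive roots lies in the
interior of the zonotope $\sum_i[0,1]\beta_i$. Conditions of this shape occur in
Van den Bergh's criterion for modules of covariants to be Cohen--Macaulay
\cite{VdBcov}. The volume estimate in Step \ref{st1} below is of the kind used
by Benoist and Kobayashi to study tempered representations \cite{BK}. The device
of pushing a top form forward from a resolution goes back to Kashiwara's work on
$b$-functions \cite{Kashiwara}.

We use the decomposition theorem in the following form.

\begin{theorems}\label{decomp}
If $f:Z\to Y$ is a projective morphism of smooth complex varieties, then the
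right $\Dscr_Y$-module $\mathcal H^0(f_+\omega_Z)$ is semisimple.
\end{theorems}

This is \cite[Th\'eor\`eme 6.2.5]{BBD} combined with the Riemann--Hilbert
correspondence \cite[Chapter 7]{HTT}; see also \cite{Saito}.

\begin{propositions}\label{semisimple}
If \eqref{good} holds, then $D(S)\,\rho\,D(S)\subset\End_\CC(S)$ is a semisimple
$D(S)$-bimodule.
\end{propositions}

\begin{proof}
Put $X=G\times V$ and $Y=V\times V$, and consider
\[
\sigma:X\to Y,\qquad\sigma(g,v)=(v,gv).
\]
Let $\Omega=dg\wedge dv$, where $dg$ is a left invariant algebraic volume form
on $G$ and $dv$ is a constant volume form on $V$. The associated measure
$|\Omega|^2$ is the product of a Haar measure and a Lebesgue measure.

\begin{step}\label{st1}
\emph{The inverse image under $\sigma$ of a bounded set has finite measure.}

Choose a $K$-invariant Hermitian norm on $V$, and an orthonormal basis of weight
vectors. Their weights are the $-\beta_i$. For $r>0$ let $\nu(g)$ be the volume
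of $\{v:\|v\|\le r,\ \|gv\|\le r\}$. We have to show that $\nu$ is integrable
over $G$.

The function $\nu$ is $K$-bi-invariant, and $K$ meets every component of $G$.
Let $\af=\Hom(\Gm,T)\otimes\RR$, with dominant chamber $\af^+$. By the
integration formula for the Cartan decomposition
\cite[Proposition 5.28]{Knapp}, in which all roots of a complex group have
multiplicity two, the integral of $\nu$ is a constant multiple of
\begin{equation}\label{KAK}
\int_{\af^+}\nu(e^\lambda)\prod_{\alpha>0}\sinh^2\langle\lambda,\alpha\rangle
\,d\lambda .
\end{equation}
The set whose volume is $\nu(e^\lambda)$ is contained in a product of discs of
radii $r\exp(-\langle-\lambda,\beta_i\rangle_+)$. So the integrand is at most a
constant times
\[
\exp\Bigl(-2\sum_i\langle-\lambda,\beta_i\rangle_+
+2\sum_{\alpha\in\Phi}\langle-\lambda,\alpha\rangle_+\Bigr).
\]
Here we have used $\Phi=-\Phi$. By \eqref{good}, homogeneity, and the
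compactness of the unit sphere of $\af$, this is at most
$e^{-\varepsilon\|\lambda\|}$ for some $\varepsilon>0$. Hence \eqref{KAK}
converges.
\end{step}

\begin{step}\label{st2}
\emph{The form $\Omega$ extends to a relative compactification.}

By resolution of singularities, $X$ is a dense open subset of a smooth variety
$\overline X$ to which $\sigma$ extends as a projective morphism
$\overline\sigma:\overline X\to Y$. Every point of $\overline X$ has an analytic
neighbourhood with bounded image in $Y$. So by Step \ref{st1}, the rational form
$\Omega$ is locally square integrable on $\overline X$. A top form with a pole
along a divisor is not square integrable near a general point of that divisor.
Therefore $\Omega$ is regular on $\overline X$.
\end{step}

\begin{step}\label{st3}
\emph{The class of $\Omega$ generates a semisimple $D(Y)$-module.}

Let $n=\dim X$, let $y_j$ be linear coordinates on $Y$, and let $D(Y)$ be the
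corresponding Weyl algebra. The direct image $\overline\sigma_+\omega_{\overline X}$
is $R\overline\sigma_*$ of the relative de Rham complex
\[
\mathcal K=\Omega^{n+\bullet}_{\overline X}
\otimes_{\overline\sigma^{-1}\Oscr_Y}\overline\sigma^{-1}\Dscr_Y ,
\]
which lies in degrees $-n,\dots,0$ and has differential
\[
d(\eta\otimes P)=d\eta\otimes P+
\sum_jd(\overline\sigma^*y_j)\wedge\eta\otimes\partial_{y_j}P .
\]
Consider the right $D(Y)$-modules
$\overline N=\mathbb H^0(\overline X,\mathcal K)$ and
$N=\mathbb H^0(X,\mathcal K|_X)$. Since $Y$ is affine, $\overline N$ is the
module of global sections of
$\mathcal H^0(\overline\sigma_+\omega_{\overline X})$. It is semisimple by
Theorem \ref{decomp}.

By Step \ref{st2}, $\Omega\otimes1$ is a global section of the last term
$\mathcal K^0$, and so it defines a class in $\overline N$. Its restriction
$[\Omega]\in N$ thus lies in the image of the $D(Y)$-linear map
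$\overline N\to N$. Submodules and quotients of semisimple modules are
semisimple, so $[\Omega]D(Y)$ is semisimple.
\end{step}

\begin{step}
\emph{There is a $D(Y)$-linear map $N\to\End_\CC(S)$ sending $[\Omega]$ to
$\rho$.}

Let $v_i$ be coordinates on $V$, and put $\partial_i=\partial/\partial v_i$. Let
$P\mapsto P^t$ be the anti-automorphism of $D(S)$ with $v_i^t=v_i$ and
$\partial_i^t=-\partial_i$. We regard the bimodule $\End_\CC(S)$ as a right
module over $D(Y)=D(S)\otimes D(S)$ by the rule
$\theta\cdot(P\otimes Q)=P^t\theta Q$.

As $X$ is affine, $N$ is the cokernel of
$d:\Gamma(X,\mathcal K^{-1})\to\Gamma(X,\mathcal K^0)$. The fields $\partial_i$,
together with a basis of the right invariant vector fields on $G$, form a frame
on $X$. Each member $\xi$ of this frame preserves $\Omega$. The forms
$h\,\iota_\xi\Omega$, with $h\in\CC[X]$, span the $(n-1)$-forms on $X$. Applying
$d$ to them, we see that $N$ is the quotient of
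$\CC[X]\Omega\otimes_{\CC[Y]}D(Y)$ by the right submodule generated by the
elements
\begin{equation}\label{relation}
\xi(h)\Omega\otimes1+\sum_jh\,\xi(\sigma^*y_j)\,\Omega\otimes\partial_{y_j}.
\end{equation}

For $h\in\CC[X]$ define $T_h\in\End_\CC(S)$ by
\[
T_h(s)(v)=\int_Kh(g,v)\,s(gv).
\]
Then $T_1=\rho$, and $T_{h\sigma^*(s'\otimes s'')}=s'\,T_h\,s''$ for
$s',s''\in S$. So $h\Omega\otimes(P\otimes Q)\mapsto P^tT_hQ$ is a well defined
$D(Y)$-linear map on $\CC[X]\Omega\otimes_{\CC[Y]}D(Y)$. It sends
\eqref{relation} to the operator
\[
T_{\xi(h)}-\sum_i\partial_i\,T_{h\xi(v_i)}+\sum_iT_{h\xi((gv)_i)}\,\partial_i .
\]
By the chain rule, the value of this operator on $s\in S$ is
\[
\int_K\xi\bigl(h(g,v)s(gv)\bigr)-\sum_i\partial_i\int_K\xi(v_i)\,h(g,v)s(gv).
\]
If $\xi=\partial_l$, the two terms cancel. If $\xi$ is a right invariant field
on $G$, then $\xi(v_i)=0$. The first term then vanishes as well, by the
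invariance of Haar measure and the fact that $\gf$ is the complexification of
the Lie algebra of $K$. Hence our map factors through $N$.
\end{step}

The bimodule $D(S)\rho D(S)$ is the image of $[\Omega]D(Y)$ under this map. It
is therefore semisimple by Step \ref{st3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
By Lemma \ref{basic}(1), it is enough to show that every non-zero $f\in R$
generates the unit ideal of $D(R)$. By Proposition \ref{semisimple} there is a
decomposition of bimodules
\[
D(S)\rho D(S)=L\oplus L',\qquad\text{where }L=D(S)\,f\rho\,D(S).
\]
Write $\rho=\ell+\ell'$ accordingly. Then $f\ell'=f\rho-f\ell$ lies in
$L\cap L'=0$. As $\ell'$ is a map from $S$ to the domain $S$, it follows that
$\ell'=0$. Thus
\[
\rho=\sum_iP_i\,f\rho\,Q_i\qquad\text{with }P_i,Q_i\in D(S).
\]
Compose on the left with $\rho$, and restrict to $R$. Since $\rho|_R$ is the
identity, we obtain
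\[
1=\sum_i(\rho P_i|_R)\;f\;(\rho Q_i|_R).
\]
The operators in parentheses belong to $D(R)$ by Lemma \ref{basic}(2).
\end{proof}

\subsection{Applications}

We first compare Theorem \ref{thB} with the counterexamples.

\begin{corollarys}
Let $b\ge1$ and $m\ge2$, and let $R$ be the homogeneous coordinate ring of
$\operatorname{Gr}(2,4)\times\PP^{m-1}$ with respect to $\Oscr(1,b)$. The
following are equivalent:
\begin{enumerate}
\item $D(R)$ is simple;
\item $m>b$;
\item the representation \eqref{rep}, with $a=b$, satisfies \eqref{good}.
\end{enumerate}
If $m=b$, this representation satisfies \eqref{good} with $\ge$ in place of $>$.
\end{corollarys}

\begin{proof}
Proposition \ref{kunneth} shows that (1) implies (2), and Theorem \ref{thB}
shows that (3) implies (1). For $\lambda=(s,t)\ne0$, condition \eqref{good}
reads
\[
4(|s|+bt)_++4(-|s|+bt)_++2m(-t)_+>2|s| .
\]
This is clear for $t\ge0$. For $t<0$ the left hand side is at least
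\[
2(|s|-b|t|)+2m|t|=2|s|+2(m-b)|t| .
\]
This shows that (2) implies (3), and it proves the last assertion.
\end{proof}

\begin{corollarys}
Let $G$ be a connected semisimple complex group with Lie algebra $\gf$. Then
$D(S(W)^G)$ is simple in each of the following cases.
\begin{enumerate}
\item $W=\gf\oplus W'$, where $\gf$ acts faithfully on $W'$. This includes the
invariants of two or more matrices under simultaneous conjugation.
\item $W=U^{\oplus l}$, where $\gf$ acts faithfully on $U$ and
$l\ge2\dim U-1$.
\item $\gf$ is simple, and $W/W^G$ does not belong to a certain finite list of
representations depending only on $G$.
\item $G=\SL_2$, and $W$ is arbitrary.
\end{enumerate}
\end{corollarys}

\begin{proof}
Put $\delta_W(\lambda)=\sum_i|\langle\lambda,\beta_i\rangle|$. The weights of a
representation of $G$ sum to zero. So \eqref{good} says that
$\delta_W(\lambda)>\delta_\gf(\lambda)$ for all $\lambda\ne0$. The function
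$\delta_W$ is additive in $W$, and it is a norm when $\gf$ acts faithfully. This
proves (1). For (2), the inclusion $\gf\subset U\otimes U^*$ and the triangle
inequality give $\delta_\gf\le2(\dim U-1)\delta_U$.

In case (3) the Weyl group acts irreducibly on $\af$. By compactness there is
then $c>0$ such that
$\max_w|\langle\lambda,w\mu\rangle|\ge c\|\lambda\|\|\mu\|$ for all $\lambda$
and $\mu$, where $w$ runs through the Weyl group. If the irreducible summands of
$W$ have highest weights $\mu_j$, it follows that
$\delta_W(\lambda)\ge c\|\lambda\|\sum_j\|\mu_j\|$. So \eqref{good} holds as
soon as $\sum_j\|\mu_j\|$ exceeds a constant. This leaves finitely many
possibilities for $W/W^G$.

For (4), let $U$ be the standard representation, and evaluate at the coroot. We
find $\delta_\gf=4$, $\delta_U=2$, $\delta_{S^2U}=4$, and $\delta_{S^jU}\ge8$
for $j\ge3$. So \eqref{good} fails only when $W/W^G$ is $0$, $U$, $U\oplus U$ or
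$S^2U$. In these cases $S(W)^G$ is a polynomial ring.
\end{proof}

Combining (4) with the case of tori \cite{MV}, we see that Conjecture
\ref{conLS} holds for all connected complex reductive groups of dimension at
most three. In this sense the group in Theorem \ref{thA} is as small as
possible.

Condition \eqref{good} is not necessary in general, as the exceptional
representations of $\SL_2$ show. On the other hand, the counterexamples of
\S\ref{ssec52} rely on the central torus of the group. The following question is
therefore not answered here.

\begin{questions}
Is $D(S(W)^G)$ simple for every representation $W$ of a semisimple complex group
$G$? More generally, is it simple whenever $G$ is reductive and $S(W)^G$ is
Gorenstein?
\end{questions}

\end{document}
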